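\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\def\ZZ{{\mathbb Z}}
\def\RR{{\mathbb R}}
\def\Tc{{\mathcal T}}
\DeclareMathOperator{\conv}{conv}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Example}[Theorem]{Example}
\newtheorem{Question}[Theorem]{Question}

\begin{document}

\title{Dilated lattice tetrahedra with no squarefree initial ideal}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By the Knudsen--Mumford--Waterman theorem, every lattice polytope $P$ has a dilation $cP$ with a regular unimodular triangulation, and the toric ideal of $cP$ then has a squarefree initial ideal. We prove that, for every $d\geq 3$, the factor $c$ cannot be bounded in terms of the dimension $d$ of $P$. More precisely, if the Euclidean algorithm for the coprime pair $(p,q)$ takes $n$ steps, then the empty tetrahedron $T(p,q)$ requires a factor of order at least $n/\log n$. This is in contrast with the theorem of Kantor and Sarkaria that, without regularity, $c=4$ suffices in dimension $3$.
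\end{abstract}

\maketitle

\section*{Introduction}
Hibi and Matsuda \cite{HibiMatsuda} prove that twinned order polytopes with the origin in their interior are normal by exhibiting squarefree initial ideals of their toric ideals. An arbitrary lattice polytope acquires such an initial ideal after a suitable dilation, by the theorem of Knudsen, Mumford and Waterman \cite[Chapter III]{KKMS}. The subject of this paper is whether a dilation factor depending only on the dimension is enough. The answer is negative, already for tetrahedra.

Let $P\subset\RR^d$ be a lattice polytope of dimension $d$. All vertices of a triangulation of $P$ are required to be lattice points. A triangulation is {\em unimodular} if each of its $d$-simplices has normalized volume $1$. It is {\em regular} if its $d$-simplices are the maximal domains of linearity of a convex function on $P$. We call $P$ {\em normal} if, for each $k \geq 1$, every lattice point of $kP$ is a sum of $k$ lattice points of $P$. Write $I_P$ for the toric ideal of $P\cap\ZZ^d$. If $P\cap\ZZ^d$ affinely generates $\ZZ^d$, then $I_P$ has a squarefree initial ideal if and only if $P$ has a regular unimodular triangulation \cite[Corollary 8.9]{Sturmfels}.

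Several neighboring properties do hold after a uniform dilation. The polytope $cP$ is normal for $c\geq d-1$, and its toric ring is Koszul for $c\geq d$ \cite{BGT}. It is covered by unimodular simplices once $c$ exceeds a bound depending only on $d$ \cite{BG}. For triangulations, the existence of a uniform factor is a long-standing problem; see \cite{HPPS}. In dimension $2$ one can take $c=1$. In dimension $3$, Kantor and Sarkaria \cite{KS} show that $4P$ always has a unimodular triangulation, and Santos and Ziegler \cite{SZ} extend this to all $c\geq 6$. These results do not give regularity. The effective bound of \cite{HPPS} and the threshold of Liu \cite{Liu} depend on $P$. To our knowledge the problem for regular triangulations, which is the form needed for Gr\"obner bases and for projective semistable reduction, was open for every $d\geq3$.

For coprime integers $0<p<q$, set
\[
T(p,q)=\conv\{(0,0,0),\,(1,0,0),\,(0,0,1),\,(p,q,1)\}.
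\]
This tetrahedron has normalized volume $q$ and is {\em empty}, that is, its only lattice points are its vertices. Up to lattice equivalence, every empty tetrahedron which is not unimodular has this form \cite{White}. Let $n(p,q)$ be the number $n$ of divisions in the Euclidean algorithm
\[
r_0=q,\quad r_1=p,\quad r_{i-1}=\kappa_ir_i+r_{i+1},\quad r_0>r_1>\cdots>r_n=1,\quad r_{n+1}=0.
\]

In Section $1$ we attach to a regular triangulation of $cT(p,q)$ a sequence of $c+1$ plane tropical curves. The first is horizontal, the last is vertical, and flat edges of one curve cannot meet steep edges of the next (Lemma \ref{crossing}). Section $2$ contains the main new idea. It introduces a barrier, called a wall, which is passed from the flat edges of each curve to those of the next (Lemma \ref{transfer}). In Section $3$ we deduce that, if $cT(p,q)$ has a regular unimodular triangulation, then
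\[
n(p,q)<c\,(38+16\log_2c)
\]
(Theorem \ref{main}). Hence there is no uniform factor in any dimension $d\geq3$ (Corollary \ref{nouniform}). Consequences for normal Gorenstein Fano polytopes and for projective toric resolutions follow (Corollaries \ref{Fano} and \ref{cones}). Section $4$ gives examples and the questions which remain. Background on toric ideals and triangulations can be found in \cite{Sturmfels} and \cite{HPPS}.

\section{Slices of empty tetrahedra}
Fix $T=T(p,q)$, $n=n(p,q)$ and an integer $c\geq1$. As in \cite{KS} and \cite{SZ}, we slice $cT$ into rectangles. The linear map $(X,Y,t)\mapsto(Y,\,qX-pY,\,t)$ multiplies volumes by $q$ and takes $\ZZ^3$ to $\Lambda\times\ZZ$, where
\[
\Lambda=\ZZ(0,q)+\ZZ(1,-p).
\]
We use the new coordinates throughout this section. The slice of $cT$ at height $t\in[0,c]$ is
\[
P_t=[0,qt]\times[0,q(c-t)].
\]

Define $m_0=0$, $m_1=1$ and $m_{i+1}=\kappa_im_i+m_{i-1}$ for $1\leq i\leq n$. The vectors $w_i=(m_i,(-1)^ir_i)$ satisfy $w_{i+1}=w_{i-1}+\kappa_iw_i$. Thus $w_i,w_{i+1}$ is a basis of $\Lambda$, and $m_{i+1}r_i+m_ir_{i+1}=q$. Since the $m_i$ are nondecreasing and the $r_i$ are decreasing, we have
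\begin{equation}\label{growth}
m_{i+1}r_i\geq q/2,\qquad m_{i+2}\geq2m_i,\qquad r_i\geq2r_{i+2}.
\end{equation}
Put $\sigma_i=m_i/r_i$ for $1\leq i\leq n$. These numbers are positive and increasing, and $\sigma_{i+2}\geq4\sigma_i$. The first lemma is a form of the classical best approximation property of continued fractions.

\begin{Lemma}\label{euclid}
Let $i\geq1$, $l\geq0$ and $j=i+2l+2\leq n$. If nonzero vectors $u,v\in\Lambda$ satisfy $|u_1|\leq\sigma_i|u_2|$ and $|v_1|\geq\sigma_j|v_2|$, then $|\det(u,v)|>2^{l-2}q$.
\end{Lemma}

\begin{proof}
Write $u=\alpha w_i+\alpha' w_{i+1}$ with $\alpha,\alpha'\in\ZZ$. If $\alpha\alpha'\geq0$, then $|u_1|\geq m_i$. If $\alpha\alpha'<0$, then $|u_2|\geq r_i$. As $|u_1|\leq\sigma_i|u_2|$, in both cases $|u_2|\geq r_i$. The same alternative for the basis $w_j,w_{j+1}$ gives $|v_1|\geq m_j$. Moreover, $|u_1v_2|\leq(\sigma_i/\sigma_j)|u_2v_1|\leq|u_2v_1|/4$. By (\ref{growth}),
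\[
|\det(u,v)|\geq\tfrac34\,r_im_j\geq\tfrac34\cdot2^l\,r_im_{i+1}\geq\tfrac38\cdot2^lq.\qedhere
\]
\end{proof}

Let $\psi$ be a function on $\RR^2$ which is the maximum of finitely many affine functions and is not itself affine. Its maximal domains of linearity are closed convex polygons, possibly unbounded, which we call {\em regions}. The union $\Gamma$ of their edges is the {\em tropical curve} of $\psi$. Edges are always closed. The {\em slope} of an edge means the absolute value of its usual slope, and lies in $[0,\infty]$.

Now let $\Tc$ be a regular triangulation of $cT$, given by a convex function $\varphi$. For $0\leq t\leq c$ define
\[
\psi_t(\xi)=\max_{x\in P_t}\bigl(\langle\xi,x\rangle-\varphi(x,t)\bigr),\qquad\xi\in\RR^2,
\]
and let $B_t(\xi)\subset P_t$ be the convex set on which the maximum is attained. The maximum can be restricted to the finite set $V_t$ of vertices of the slices of the tetrahedra of $\Tc$. Since $P_t$ is not a point, $\psi_t$ is not affine. Write $\Gamma_t$ for its tropical curve. The function $\psi_0$ depends only on $\xi_2$, and $\psi_c$ only on $\xi_1$. Hence
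\begin{equation}\label{ends}
\text{$\Gamma_0$ consists of horizontal lines, and $\Gamma_c$ of vertical lines.}
\end{equation}

\begin{Lemma}\label{crossing}
Suppose that every tetrahedron of $\Tc$ has normalized volume at most $\mu$. Let $2^l\geq8c^4\mu$, $i\geq1$ and $j=i+2l+2\leq n$. Then, for each integer $0\leq t<c$, no edge of $\Gamma_t$ of slope at most $\sigma_i$ meets an edge of $\Gamma_{t+1}$ of slope at least $\sigma_j$.
\end{Lemma}

\begin{proof}
Suppose that two such edges meet at $\xi$. The first separates two regions on which $\psi_t$ has distinct gradients $x,x'\in V_t$. Both $x$ and $x'$ belong to $B_t(\xi)$, and the edge is perpendicular to $x-x'$. A point of $V_t$ is either a vertex of $\Tc$ or a point where an edge of $\Tc$ crosses height $t$. It therefore lies in $\frac1e\Lambda$ for some integer $1\leq e\leq c$. Hence $x-x'=\lambda u$ with $u\in\Lambda$ primitive and $\lambda\geq c^{-2}$, and $|u_1|\leq\sigma_i|u_2|$. In the same way $B_{t+1}(\xi)$ contains a segment with direction vector $\lambda'v$, where $0\neq v\in\Lambda$, $\lambda'\geq c^{-2}$ and $|v_1|\geq\sigma_j|v_2|$.

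We next use the observation underlying the Cayley trick \cite{HRS}. The part of the epigraph of $\varphi$ between heights $t$ and $t+1$ is a polyhedron all of whose vertices have height $t$ or $t+1$. Each of its points at height $t+\frac12$ is thus the midpoint of one of its points at height $t$ and one at height $t+1$. This gives $2\psi_{t+1/2}\leq\psi_t+\psi_{t+1}$. By the convexity of $\varphi$, it follows that $B=B_{t+1/2}(\xi)$ contains $\frac12(B_t(\xi)+B_{t+1}(\xi))$. Therefore
\[
\operatorname{area}(B)\geq\frac{|\det(u,v)|}{4c^4}.
\]

Since $\varphi$ is affine on the convex set $B\times\{t+\frac12\}$, this set lies in a single tetrahedron of $\Tc$. That tetrahedron has a vertex at height at most $t$ and a vertex at height at least $t+1$, so its volume is at least $\operatorname{area}(B)/3$. On the other hand, its volume is at most $\mu q/6$. Hence $|\det(u,v)|\leq2c^4\mu q\leq2^{l-2}q$, contrary to Lemma \ref{euclid}.
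\end{proof}

\section{Walls}
This section concerns only the geometry of the real plane. Let $\sigma>0$. A {\em $\sigma$-transversal} is a curve
\[
\beta=\{(g(y),y):y\in\RR\},\qquad\text{where}\quad|g(y)-g(y')|\leq\frac{|y-y'|}{2\sigma}.
\]
A {\em $\sigma$-wall of depth $k$} is a chain of nonempty sets $W_0\subset W_1\subset\cdots\subset W_k\subset\RR^2$ with the following property:
\begin{itemize}
\item[(W)] for each $0 \leq i<k$, each $a\in W_i$ and each $\sigma$-transversal $\beta$, there is a point $b\in W_{i+1}\cap\beta$ with $|b_2-a_2|\leq\sigma|b_1-a_1|$.
\end{itemize}
We say that the wall lies in a set, or meets a set, if $W_k$ does. A $\sigma$-wall is also a $\sigma'$-wall for every $\sigma'\geq\sigma$. A horizontal line, taken for all the $W_i$, is a $\sigma$-wall of any depth for every $\sigma$. The sets $W_i$ need not be connected. This freedom is what allows a wall to be moved onto the edges of a tropical curve.

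Fix a tropical curve $\Gamma$. We measure distances with the norm
\[
\|\xi\|=6|\xi_1|+|\xi_2|.
\]
An {\em arc of radius $r>0$ centered at $z$} is a subset of $\Gamma$ which is the graph of a $24$-Lipschitz function $f$ on $[z_1-r,z_1+r]$ with $f(z_1)=z_2$. The center of an arc lies on an edge of slope at most $24$.

Consider such an arc and a $24$-transversal $\beta$ given by $g$, and put $\delta=|g(z_2)-z_1|$. If $2\delta\leq r$, then $g\circ f$ is $\frac12$-Lipschitz and maps $[z_1-2\delta,z_1+2\delta]$ into itself, so it has a fixed point there. Thus
\begin{equation}\label{fixed}
\text{if $2\delta\leq r$, then $\beta$ meets the arc at a point $z'$ with $|z'_1-z_1|\leq2\delta$.}
\end{equation}

\begin{Lemma}\label{local}
Let $W_0\subset\cdots\subset W_{k+1}$ be a $1$-wall which meets no edge of $\Gamma$ of slope greater than $2$. Let $b\in W_k$, let $\rho$ be the distance from $b$ to $\Gamma$, and let $\beta$ be a $24$-transversal through $b$. Then $\beta$ contains the center $z$ of an arc of radius $r\geq\rho/24$ such that $\|z-b\|\leq3\rho$.
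\end{Lemma}

\begin{proof}
Suppose first that $\rho=0$. All edges through $b$ have slope at most $2$. Since the regions are convex, $\Gamma$ leaves $b$ both to the left and to the right. Hence $z=b$ is the center of an arc.

Now let $\rho>0$. Translate $b$ to the origin, let $R$ be the region containing it, and put $h=\rho/6$. The ball of radius $\rho$ about the origin is the quadrilateral with vertices $(\pm h,0)$ and $(0,\pm\rho)$. It lies in $R$, and at least one of its vertices lies on the boundary $\partial R$.

We claim that $(0,\rho)$ or $(0,-\rho)$ lies on $\partial R$. Suppose not. After a reflection we may assume that $(h,0)\in\partial R$. Every supporting line of $R$ at $(h,0)$ has slope greater than $6$. Describe the right-hand boundary of $R$ by the concave piecewise linear function $g(y)=\max\{x:(x,y)\in R\}$. Then $g(0)=h$, and $|g'|<1/6$ near $0$. Let $J$ be the closure of the set where $|g'|<1/2$. By concavity $J$ is an interval containing $0$, and the graph of $g$ over $J$ consists of edges of slope greater than $2$.

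Extend $g|_J$ to $\RR$ by constants. This defines a $1$-transversal. By (W) it contains a point $a\in W_{k+1}$ with $|a_2|\leq|a_1|$. Since $|a_1|\leq h+|a_2|/2$, we obtain
\[
|a_1|\leq2h,\qquad|a_2|\leq2h.
\]
The wall meets no edge of slope greater than $2$, so $a_2\notin J$. After a reflection we may assume that $a_2>y_0=\max J$. Then $a_1=g(y_0)$. We have $g'>-1/2$ to the left of $y_0$, and $g'\leq-1/2$ to the right of $y_0$, wherever $g'$ is defined. Hence the linear function $2x+y$ attains its maximum over $R$ at $(a_1,y_0)$. As $(0,\rho)\in R$, this yields
\[
\rho\leq2a_1+y_0<6h=\rho,
\]
a contradiction. The claim follows.

By symmetry assume that $(0,\rho)\in\partial R$. The upper boundary of $R$ over $[-h,h]$ is the graph of a concave function $f\geq0$ with $f(0)=\rho$. Concavity gives $f(x)\leq2\rho-f(-x)\leq2\rho$. It follows that $f$ is Lipschitz on $[-h/2,h/2]$ with constant $2\rho/(h/2)=24$. We have found an arc of radius $\rho/12$ centered at $(0,\rho)$.

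Since $\beta$ passes through the origin, (\ref{fixed}) applies to this arc with $\delta\leq\rho/48$. So $\beta$ meets the arc at a point $z$ with $|z_1|\leq\rho/24$ and $|z_2|\leq2\rho$. This point is the center of an arc of radius $\rho/24$, and $\|z\|\leq3\rho$.
\end{proof}

\begin{Lemma}\label{transfer}
Let $k\geq1$ and $C=2^{16}k$. Suppose that there is a $\sigma$-wall of depth $k+1$ which meets no edge of $\Gamma$ of slope greater than $2\sigma$. Then a $C\sigma$-wall of depth $k$ lies in the union of the edges of $\Gamma$ of slope at most $C\sigma$.
\end{Lemma}

\begin{proof}
After rescaling the second coordinate, we may assume that $\sigma=1$. Let $W_0\subset\cdots\subset W_{k+1}$ be the given wall. Put
\[
\varepsilon=\frac1{4k},\qquad K_i=102\,(1-2\varepsilon)^{-i}-30\quad(0\leq i\leq k).
\]
Since $(1-2\varepsilon)^k\geq1/2$, we have
\[
72=K_0<\cdots<K_k\leq174,\qquad K_i+60\varepsilon=(1-2\varepsilon)K_{i+1}.
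\]
For $0\leq i\leq k$, let $W'_i$ be the set of points $z$ for which there exist $r>0$ and $a\in W_i$ such that
\begin{equation}\label{witness}
\text{$z$ is the center of an arc of radius $r$, and $\|z-a\|\leq K_ir$.}
\end{equation}
These sets form a chain and lie on edges of slope at most $24$. Lemma \ref{local}, applied to a point of $W_0$ and the vertical line through it, shows that $W'_0\neq\emptyset$.

It remains to verify (W) with the constant $C$. Let $i<k$, let $z\in W'_i$, and choose $r$ and $a$ as in (\ref{witness}). Let $\beta$ be a $C$-transversal, given by $g$, and put $\delta=|g(z_2)-z_1|$. We look for $z'\in W'_{i+1}\cap\beta$ with $|z'_2-z_2|\leq C|z'_1-z_1|$.

\smallskip
{\em Case 1: $\delta\leq\varepsilon r$.} By (\ref{fixed}), $\beta$ meets the arc centered at $z$ at a point $z'$ with $|z'_1-z_1|\leq2\varepsilon r$. We have $|z'_2-z_2|\leq24|z'_1-z_1|$. The point $z'$ is the center of an arc of radius $r'=(1-2\varepsilon)r$, and
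\[
\|z'-a\|\leq K_ir+60\varepsilon r=K_{i+1}r'.
\]
Since $a\in W_{i+1}$, we conclude that $z'\in W'_{i+1}$.

\smallskip
{\em Case 2: $\delta>\varepsilon r$.} Put $D=\|z-a\|$. Then $D\leq174r\leq696k\delta$. As $\beta$ is also a $1$-transversal, there is $b\in W_{i+1}\cap\beta$ with $|b_2-a_2|\leq|b_1-a_1|$. Now $|g(a_2)-a_1|\leq\delta+D$, and so
\[
|b_1-a_1|\leq|g(b_2)-g(a_2)|+\delta+D\leq\tfrac12|b_1-a_1|+\delta+D.
\]
Thus $\|b-a\|\leq14(\delta+D)$, and
\[
\|b-z\|\leq15D+14\delta\leq10454k\delta\leq C\delta/6.
\]
Because $z\in\Gamma$, the distance $\rho$ from $b$ to $\Gamma$ is at most $C\delta/6$. Since $b\in W_k$, Lemma \ref{local} provides a point $z'\in\beta$ which is the center of an arc of some radius $r'$ with $\|z'-b\|\leq3\rho\leq72r'$. Hence $z'\in W'_{i+1}$. Finally,
\[
|z'_2-z_2|\leq\|z'-b\|+\|b-z\|\leq\tfrac23C\delta,
\]
and, since $z'\in\beta$,
\[
|z'_1-z_1|\geq\delta-\frac{|z'_2-z_2|}{2C}\geq\tfrac23\delta.
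\]
This gives the required inequality.
\end{proof}

\section{Squarefree initial ideals}
The main theorem applies to all regular triangulations, and bounds the volume of the largest tetrahedron from below.

\begin{Theorem}\label{main}
Let $0<p<q$ be coprime and let $c$ and $\mu$ be positive integers. Suppose that $cT(p,q)$ has a regular triangulation in which every tetrahedron has normalized volume at most $\mu$. Then
\[
n(p,q)<c\,(38+16\log_2c+4\log_2\mu).
\]
\end{Theorem}

\begin{proof}
We use the notation of Section $1$. Let $l$ be the least integer with $2^l\geq2^8c^4\mu$. Then
\[
4^l\geq2^{16}c,\qquad4l+2<38+16\log_2c+4\log_2\mu.
\]
Put $i(t)=1+t(4l+2)$. It is enough to show that $n<i(c)$, so suppose that $n\geq i(c)$. We prove the following for $t=0,1,\ldots,c$:
\begin{itemize}
\item[$(*)_t$] a $\sigma_{i(t)}$-wall of depth $c+1-t$ lies in the union of the edges of $\Gamma_t$ of slope at most $\sigma_{i(t)}$.
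\end{itemize}
By (\ref{ends}), $\Gamma_0$ contains a horizontal line, and $(*)_0$ holds.

Assume $(*)_t$ for some $t<c$, and set $j=i(t)+2l+2$. The wall in $(*)_t$ is also a $\sigma_j$-wall. By Lemma \ref{crossing} it meets no edge of $\Gamma_{t+1}$ of slope at least $\sigma_j$. Apply Lemma \ref{transfer} to $\Gamma_{t+1}$ with $\sigma=\sigma_j$ and $k=c-t$. Since $i(t+1)=j+2l$, we have
\[
2^{16}k\,\sigma_j\leq4^l\sigma_j\leq\sigma_{i(t+1)},
\]
and $(*)_{t+1}$ follows.

A wall is nonempty, so $(*)_c$ shows that $\Gamma_c$ has an edge of finite slope. This contradicts (\ref{ends}).
\end{proof}

The number $n(p,q)$ is unbounded, since $n(F_{m+1},F_{m+2})=m$ for the Fibonacci numbers $F_1=F_2=1$, $F_3=2,\ldots$. We also recall that a regular unimodular triangulation of a polytope restricts to one of each of its faces.

\begin{Corollary}\label{nouniform}
Let $d\geq3$ and $N\geq2$. There is a lattice simplex $P$ of dimension $d$ such that none of $P,2P,\ldots,NP$ has a regular unimodular triangulation. For $2\leq c\leq N$, no initial ideal of $I_{cP}$ is squarefree.
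\end{Corollary}

\begin{proof}
Choose $T=T(p,q)$ with $n(p,q)\geq N(38+16\log_2N)$. Let $P\subset\RR^d$ be the convex hull of $T\times\{0\}$ and the last $d-3$ unit coordinate vectors. Then $cT$ is a face of $cP$, and Theorem \ref{main} with $\mu=1$ gives the first assertion. For $c\geq2$ the polytope $cT$ is normal \cite{BGT}, so the lattice points of $cP$ affinely generate $\ZZ^d$. The second assertion now follows from \cite[Corollary 8.9]{Sturmfels}.
\end{proof}

A lattice polytope is {\em Gorenstein Fano} if it has an interior lattice point at lattice distance $1$ from every facet. The normal Gorenstein Fano polytopes of \cite{HibiMatsuda} have squarefree initial ideals without any dilation. The next corollary shows that, for the class as a whole, no fixed dilation is enough.

\begin{Corollary}\label{Fano}
For every $N$ there is a normal Gorenstein Fano polytope $Q$ such that none of $I_Q,I_{2Q},\ldots,I_{NQ}$ has a squarefree initial ideal.
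\end{Corollary}

\begin{proof}
By Theorem \ref{main}, choose $T=T(p,q)$ so that $cT$ has no regular unimodular triangulation for $c\leq4N$. The polytope $4T$ is normal, and the sum of the vertices of $T$ is an interior lattice point of it. We apply the wedge construction of Haase and Melnikov \cite{HaaseMelnikov}.

Let $P$ be a normal polytope with an interior lattice point $o$. Suppose that a facet is given by a primitive integral affine inequality $u\geq0$ with $u(o)\geq2$. Put
\[
P'=\{(x,y):x\in P,\ 0\leq y\leq u(x)\}.
\]
This lattice polytope has $P$ as a facet. It is normal, because an integer between $0$ and $u(x_1)+\cdots+u(x_k)$ is a sum of integers $y_i$ with $0\leq y_i\leq u(x_i)$. Measured from $(o,1)$, the facet at distance $u(o)$ is replaced by two facets at distances $1$ and $u(o)-1$, and the other distances are unchanged.

Starting from $4T$, finitely many such steps produce a normal Gorenstein Fano polytope $Q$ having $4T$ as a face. Since $4cT$ is a face of $cQ$, the result follows.
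\end{proof}

Let $v_0,\ldots,v_3$ be the vertices of $T(p,q)$, and let $C(p,q)\subset\RR^4$ be the cone spanned by the vectors $(v_i,1)$. A subdivision of this cone into unimodular cones is {\em regular} if its maximal cones are the maximal domains of linearity of a convex function.

\begin{Corollary}\label{cones}
Let $N\geq1$, and let $n(p,q)$ be sufficiently large in terms of $N$.
\begin{enumerate}
\item[{\rm (i)}] Every regular subdivision of $C(p,q)$ into unimodular cones has a ray whose primitive generator has last coordinate greater than $N$.
\item[{\rm (ii)}] If $\Pi$ is the parallelepiped spanned by the vectors $(v_i,1)$, then none of $\Pi,2\Pi,\ldots,N\Pi$ has a regular unimodular triangulation.
\end{enumerate}
\end{Corollary}

\begin{proof}
(i) Suppose that all the last coordinates are at most $N$, and put $c=N!$. Intersecting with the hyperplane on which the last coordinate is $c$ gives a regular triangulation of $cT(p,q)$ with lattice vertices. A unimodular cone whose generators have last coordinates $h_0,\ldots,h_3$ gives a tetrahedron of normalized volume $c^3/(h_0h_1h_2h_3)\leq c^3$. Theorem \ref{main} then bounds $n(p,q)$ in terms of $N$.

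(ii) In a regular unimodular triangulation of $c\Pi$, the simplices containing the origin span a regular subdivision of $C(p,q)$ into unimodular cones. Its primitive generators lie in $c\Pi$, so their last coordinates are at most $4c$. Apply (i) with $4N$ in place of $N$.
\end{proof}

The cone $C(p,q)$ defines a Gorenstein terminal quotient singularity of dimension $4$, and a primitive vector with last coordinate $h$ defines a divisor of discrepancy $h-1$. Thus, by (i), these singularities have no projective toric resolutions with uniformly bounded discrepancies. Stellar subdivisions preserve regularity. Hence the search for unimodular subdivisions by short vectors \cite{BvT} cannot reach a bound depending only on the dimension by stellar subdivisions alone.

\section{Examples}
The first example separates regular unimodular triangulations from arbitrary ones in the smallest possible dimension.

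\begin{Example}
Ohsugi and Hibi \cite{OH} found a normal polytope of dimension $9$ without a regular unimodular triangulation. Consider the tetrahedron
\[
P=4\,T(F_{281},F_{282}).
\]
It has a unimodular triangulation \cite{KS}, and its toric ring is normal and Koszul \cite{BGT}. However, $n(F_{281},F_{282})=280=4\,(38+16\log_24)$. By Theorem \ref{main}, no unimodular triangulation of $P$ is regular, and $I_P$ has no squarefree initial ideal. We have not tried to optimize the constants.

More generally, let $p=F_{m+1}$ and $q=F_{m+2}$, so that $q\leq2^m$. Then every regular triangulation of $cT(p,q)$ contains a tetrahedron of normalized volume greater than $2^{-10}c^{-4}q^{1/(4c)}$.
\end{Example}

\begin{Example}
The obstruction is typical. By a theorem of Dixon \cite{Dixon}, all but $o(X^2)$ of the pairs $0<p<q\leq X$ satisfy $n(p,q)>\frac12\log q$. Consequently there is an absolute constant $\gamma>0$ with the following property. For almost all coprime pairs $(p,q)$, a regular unimodular triangulation of $cT(p,q)$ can exist only if
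\[
c\geq\gamma\,\frac{\log q}{\log\log q}.
\]
\end{Example}

\begin{Example}
Large volume alone is not an obstruction. Let $p=1$, so that $n(p,q)=1$. In the coordinates of Section $1$, the middle slice of $2T(1,q)$ contains the segment $D$ from $(0,q)$ to $(q,0)$, which has lattice length $q$. Projection along $D$ maps $2T(1,q)$ onto a lattice square of side $2$ and maps $D$ to its center. Divide the square into eight triangles with a common vertex at the center. This subdivision is regular, and their preimages are eight lattice tetrahedra having $D$ as an edge. Subdividing $D$ at its lattice points gives a regular triangulation with $8q$ tetrahedra. As $2T(1,q)$ has normalized volume $8q$, this triangulation is unimodular.
\end{Example}

Our argument uses the convex function $\varphi$ in an essential way. It does not decide whether a uniform factor exists for unimodular triangulations which need not be regular, when $d\geq4$. Nor does it apply to smooth polytopes, since the tetrahedra above are singular. We end by asking how close Theorem \ref{main} is to the truth.

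\begin{Question}
Is there an absolute constant $A$ such that, for all coprime $0<p<q$, some $cT(p,q)$ with $c\leq A\,n(p,q)$ has a regular unimodular triangulation?
\end{Question}

\begin{thebibliography}{99}
\bibitem{BG} W.~Bruns and J.~Gubeladze, Unimodular covers of multiples of polytopes, {\em Doc. Math.} {\bf 7} (2002), 463--480.
\bibitem{BGT} W.~Bruns, J.~Gubeladze and N.~V.~Trung, Normal polytopes, triangulations, and Koszul algebras, {\em J. Reine Angew. Math.} {\bf 485} (1997), 123--160.
\bibitem{BvT} W.~Bruns and M.~von Thaden, Unimodular triangulations of simplicial cones by short vectors, {\em J. Combin. Theory Ser. A} {\bf 150} (2017), 137--151.
\bibitem{Dixon} J.~D.~Dixon, The number of steps in the Euclidean algorithm, {\em J. Number Theory} {\bf 2} (1970), 414--422.
\bibitem{HaaseMelnikov} C.~Haase and I.~V.~Melnikov, The reflexive dimension of a lattice polytope, {\em Ann. Comb.} {\bf 10} (2006), 211--217.
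\bibitem{HPPS} C.~Haase, A.~Paffenholz, L.~C.~Piechnik and F.~Santos, Existence of unimodular triangulations---positive results, {\em Mem. Amer. Math. Soc.} {\bf 270} (2021), no.~1321.
\bibitem{HibiMatsuda} T.~Hibi and K.~Matsuda, Quadratic Gr\"obner bases of twinned order polytopes, arXiv:1505.04289.
\bibitem{HRS} B.~Huber, J.~Rambau and F.~Santos, The Cayley trick, lifting subdivisions and the Bohne--Dress theorem on zonotopal tilings, {\em J. Eur. Math. Soc.} {\bf 2} (2000), 179--198.
\bibitem{KS} J.-M.~Kantor and K.~S.~Sarkaria, On primitive subdivisions of an elementary tetrahedron, {\em Pacific J. Math.} {\bf 211} (2003), 123--155.
\bibitem{KKMS} G.~Kempf, F.~Knudsen, D.~Mumford and B.~Saint-Donat, ``Toroidal Embeddings I,'' Lecture Notes in Math. {\bf 339}, Springer, 1973.
\bibitem{Liu} G.~Liu, Unimodular triangulations of sufficiently large dilations, arXiv:2112.04654.
\bibitem{OH} H.~Ohsugi and T.~Hibi, A normal $(0,1)$-polytope none of whose regular triangulations is unimodular, {\em Discrete Comput. Geom.} {\bf 21} (1999), 201--204.
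\bibitem{SZ} F.~Santos and G.~M.~Ziegler, Unimodular triangulations of dilated $3$-polytopes, {\em Trans. Moscow Math. Soc.} {\bf 74} (2013), 293--311.
\bibitem{Sturmfels} B.~Sturmfels, ``Gr\"obner Bases and Convex Polytopes,'' Amer. Math. Soc., 1996.
\bibitem{White} G.~K.~White, Lattice tetrahedra, {\em Canad. J. Math.} {\bf 16} (1964), 389--396.
\end{thebibliography}

\end{document}
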